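\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\CO}{\mathcal O}
\newcommand{\ScO}{\mathscr O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fo}{\mathfrak o}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\RU}{\mathrm U}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\ba}{\boldsymbol\alpha}
\newcommand{\bb}{\boldsymbol\beta}
\newcommand{\apair}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
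\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\title[Rational wavefront sets and exponents]{Rational wavefront sets and exponents for reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a finite extension of $\mathbb Q_p$, and let $G$ be the group of $F$-points of a connected reductive group. The rational wavefront set of a representation of $G$ describes its character near the identity. We show that it also constrains the matrix coefficients at infinity.

We prove that every maximal rational wavefront orbit of a tempered representation is $F$-distinguished. This was known for classical groups. For unitary representations, we bound every exponent of every Jacquet module by an explicit number attached to a nilpotent orbit, and we show that the maximal wavefront orbits attain the bound. This extends inequalities of Bernstein and of Jacquet--Shalika from $\GL_n$ to all reductive groups. These results hold for every $p$.

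For large $p$, we also construct square-integrable representations of depth zero whose geometric wavefront sets have any prescribed number of maximal orbits, of pairwise different dimensions. Thus the uniqueness of the wavefront orbit for finite groups does not pass to depth zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$, with ring of integers $\fo$, uniformizer $\varpi$ and residue field of cardinality $q$. Let $G$ be the group of $F$-points of a connected reductive $F$-group, and let $\fg$ be its Lie algebra. Choose a nondegenerate invariant symmetric form $\apair{\ ,\ }$ on $\fg$, and a character $\psi$ of $F$ which is trivial on $\fo$ but not on $\varpi^{-1}\fo$. Unless we say otherwise, representations are smooth, complex and of finite length.

For a representation $\pi$ of $G$, the local character expansion \cite{HC99} reads
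\begin{equation}\label{lce}
\operatorname{tr}\pi(\phi\circ\log)=\sum_{\CO}c_\CO(\pi)\,\mu_\CO(\widehat\phi),
\qquad
\widehat\phi(Y)=\int_\fg\phi(X)\psi(\apair{X,Y})\,dX .
\end{equation}
Here $\phi$ is a test function supported near $0$, the sum is over the nilpotent $G$-orbits in $\fg$, and $\mu_\CO$ is an invariant measure on $\CO$. The \emph{rational wavefront set} of $\pi$ is
\[
\ScO(\pi):=\bigcup_{c_\CO(\pi)\ne0}\overline\CO ,
\]
with closures taken in the $p$-adic topology. We write $\ScO(\pi)^{\max}$ for the set of maximal orbits in $\ScO(\pi)$. We write $\ScO(\pi)^{\max,\rm st}$ for the set of maximal elements among the geometric orbits that meet $\ScO(\pi)$. A nilpotent orbit is \emph{$F$-distinguished} if it meets no Levi subalgebra of a proper parabolic $F$-subalgebra.

A cocharacter $Z$ defined over $F$ gives a grading $\fg=\bigoplus_j\fg_j$ and a parabolic subgroup $P=LU$, with
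\[
\fl=\fg_0,\qquad \fu=\bigoplus_{j>0}\fg_j,\qquad \fp=\fl\oplus\fu .
\]
The cocharacter $-Z$ gives the opposite parabolic subgroup $\overline P$. Let $i_P$ and $r_P$ be the normalized induction and Jacquet functors. The \emph{leading exponent} of $\pi$ along $Z$ is
\[
\nu_\pi(Z):=\max\{\log_q|\omega| \ :\ \omega\text{ is an eigenvalue of }Z(\varpi)\text{ on }r_P\pi\}.
\]
The maximum of the empty set is $-\infty$. For an irreducible representation $\sigma$ of $L$ with central character $\omega_\sigma$, the same definition gives $\nu_\sigma(Z)=\log_q|\omega_\sigma(Z(\varpi))|$. By Casselman's criterion \cite[III.2]{Wal03},
\begin{equation}\label{cas}
\pi\text{ tempered}\quad\Longrightarrow\quad \nu_\pi(Z)\leqslant0\ \text{ for all }Z .
\end{equation}
Finally, for a nilpotent element $f\in\fl$, let $\fg^f_j$ be its centralizer in $\fg_j$ and put
\[
\rho_f(Z):=\frac12\sum_{j>0}j\dim\fg_j^f .
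\]
Thus $\rho_0(Z)$ is the usual half sum of roots, evaluated on $Z$. It is the leading exponent of the trivial representation.

\subsection{Rational wavefront sets}

By M\oe glin--Waldspurger \cite{MW87} and Varma \cite{Va14}, the orbits in $\ScO(\pi)^{\max}$ are the largest ones for which $\pi$ has a generalized Whittaker model. For finite symplectic and orthogonal groups, Wang \cite{Wang26} has determined the corresponding orbits completely. His Theorem~1.1 says that they lie in one geometric orbit, and that the orbits supporting a model are exactly those below them. The motivation he gives is the $p$-adic problem, in particular in depth zero. The second statement has since been proved for $p$-adic groups by Deng \cite{De26}. This paper concerns the first statement, and the question of which orbits can occur for a $p$-adic group.

An expectation going back to \cite{MW87,Moe96} is that the maximal orbits of a tempered representation are $F$-distinguished. This is a condition on rational orbits, which geometric wavefront sets do not detect. M\oe glin \cite{Moe96} proved it for classical groups, and Gomez--Gourevitch--Sahi \cite{GGS21} for supercuspidal representations of all groups. Harris \cite{Ha12} proved the analogue for real groups. See \cite[Theorem~D]{GS19} for a summary. Recent work on upper bounds for geometric wavefront sets, such as \cite{AC26}, goes in the opposite direction.

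For unitary representations, one expects that a large wavefront set forces fast decay of matrix coefficients. The basic instance is the bound of Jacquet--Shalika \cite{JS81} for generic unitary representations of $\GL_n$. Bernstein \cite{Be84} extended it to inequalities for all derivatives of all unitary representations of $\GL_n$, using the mirabolic subgroup. For other groups, the theory of rank \cite{Ho82,Li89,LS06,Sa07} treats small representations. At the other extreme, the generic unitary dual has been classified for quasi-split classical groups \cite{LMT04} and, for split groups, in the Iwahori-spherical case; see \cite{BC09}. We know of no earlier inequality that applies to all orbits of all groups.

\subsection{Main results}

\begin{thm}\label{main1}
If $\pi$ is a tempered representation of $G$, then every orbit in $\ScO(\pi)^{\max}$ is $F$-distinguished. The same holds if $\pi$ is a standard module.
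\end{thm}

The reason is that a maximal orbit which meets a proper Levi subalgebra produces exponents of a definite size.

\begin{thm}\label{main2}
Let $\pi$ be any representation of $G$, let $\CO\in\ScO(\pi)^{\max}$, and let $f\in\CO\cap\fl$. Then there are eigenvalues $\omega$ of $Z(\varpi)$ on $r_P\pi$ and $\omega'$ of $Z(\varpi)^{-1}$ on $r_{\overline P}\pi$ such that $\omega\omega'=q^{2\rho_f(Z)}$. In particular,
\[
\nu_\pi(Z)+\nu_\pi(-Z)\geqslant2\rho_f(Z).
\]
\end{thm}

For unitary representations, the same number is an upper bound.

\begin{thm}\label{main3}
Let $\pi$ be a unitary representation of $G$.
\begin{enumerate}
\item[(i)] If $\sigma$ is an irreducible subquotient of $r_P\pi$ and $f\in\ScO(\sigma)$, then
\[
\nu_\sigma(Z)\leqslant\rho_f(Z).
\]
\item[(ii)] Let $\CO\in\ScO(\pi)^{\max}$ and $f\in\CO\cap\fl$. Then $r_P\pi$ has an irreducible subquotient $\sigma$ with $f\in\ScO(\sigma)$, and $\nu_\sigma(Z)=\rho_f(Z)$ for every such $\sigma$.
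\end{enumerate}
\end{thm}

For $f=0$, part (i) expresses the boundedness of matrix coefficients. The bound improves as $f$ grows. It can be stated in terms of the wavefront set of $\pi$ alone. Let $\pr:\fp\to\fl$ be the projection.

\begin{thm}\label{main4}
Let $\pi$ be an irreducible unitary representation of $G$, and let $\CO\in\ScO(\pi)^{\max}$. Then, for every $Z$,
\[
\max_{f\in\CO\cap\fl}\rho_f(Z)\ \leqslant\ \nu_\pi(Z)\ \leqslant\ \max_{f\in\pr(\CO\cap\fp)}\rho_f(Z).
\]
\end{thm}

\begin{cor}\label{generic}
Suppose that $G$ is quasi-split, and let $\pi$ be irreducible, unitary and generic. If $P\ne G$ and $f$ is regular nilpotent in $\fl$, then $\nu_\pi(Z)<\rho_f(Z)$.
\end{cor}

This applies at every finite place, ramified or not, of a globally generic unitary cuspidal automorphic representation.

\begin{exmp}
Let $G=\GL_n(F)$ and $Z(t)=\operatorname{diag}(tI_m,I_{n-m})$. If $f$ is regular nilpotent in the second block and zero in the first, then $\rho_f(Z)=m/2$. So Theorem~\ref{main3}(i) says that the derivatives of a unitary representation, twisted by $|\det|^{1/2}$, have nonnegative central exponents. These are Bernstein's inequalities in their non-strict form. For $m=1$, Corollary~\ref{generic} is the Jacquet--Shalika bound $\frac12$.
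\end{exmp}

\begin{exmp}
Let $G$ be split and exceptional, let $Z$ be the coroot of the highest root, and let $f$ be regular in $\fl$. Then $\dim\fg_2=1$, and $\dim\fg_1^f$ is the number of Jordan blocks of $f$ on $\fg_1$. The last row below is the bound of Corollary~\ref{generic}.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc}
 &G_2&F_4&E_6&E_7&E_8\\ \hline
\text{blocks on }\fg_1&4&10,4&10,6,4&16,10,6&28,18,10\\
\rho_0(Z)&3&8&11&17&29\\
\rho_f(Z)&3/2&2&5/2&5/2&5/2
\end{array}
\]
If instead $G$ has type $E_8$ and $f$ is a root vector in $\fl$, then $\dim\fg_1^f=44$ and $\rho_f(Z)=23$. This is the leading exponent of the minimal representation, whose Satake exponent is the half sum of positive roots minus the fundamental weight of the branch node. So the lower bound in Theorem~\ref{main4} is attained.
\end{exmp}

\subsection{Representations of depth zero}

M\oe glin and Waldspurger conjectured that $\ScO(\pi)^{\max,\rm st}$ is a single orbit when $\pi$ is irreducible. Tsai \cite{Ts24} disproved this with a supercuspidal representation of positive depth. In depth zero, the wavefront set is assembled from those of finite reductive groups \cite{BM97,Ok21}, for which uniqueness is a theorem. Uniqueness is known for depth-zero supercuspidal representations \cite{AGS22,Ok21} and for large classes of unipotent representations; see \cite{CMBO}. We show that it fails in depth zero, already in the discrete series. We have not found a depth-zero counterexample in the literature.

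\begin{thm}\label{main5}
Let $k\geqslant1$, $m\in\{0,k\}$ and $N=6k+5m$. Let $G$ be a suitable unramified unitary group in $N$ variables, with $d=1$, or let $G=\Sp_{2N}(F)$, with $d=2$. Assume that $p$ is large in terms of $N$ and the ramification index of $F$. Then $G$ has an irreducible square-integrable representation $\pi$ of depth zero such that $\ScO(\pi)^{\max,\rm st}$ consists of the $k+1$ orbits with partitions
\[
d\cdot[\,3k+2m+j,\ 3k+2m-2j,\ m,\ j\,],\qquad0\leqslant j\leqslant k .
\]
If $m=k$, these orbits have pairwise different dimensions.
\end{thm}

Here $d\cdot\lambda$ is obtained by multiplying each part of $\lambda$ by $d$, and zero parts are dropped. For $k=1$ and $m=0$ we get $[3,3]$ and $[4,1,1]$ for a unitary group in six variables, and $[6,6]$ and $[8,2,2]$ for $\Sp_{12}$. No smaller unitary group could serve, since the partitions of an integer less than six are totally ordered.

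\subsection{Ideas of the proof}

Following Rodier \cite{Ro75} and M\oe glin--Waldspurger, we attach to $f$ a small compact open subgroup $K_n$ with a character $\chi_n$. Let $V_n$ be the $\chi_n$-eigenspace in $\pi$. When $f\in\fl$, the compressions $T^\pm$ of $\pi(Z(\varpi))^{\pm1}$ to $V_n$ compute exponents of $r_P\pi$ and $r_{\overline P}\pi$. This is Jacquet's lemma.

The product $T^-T^+$ involves only elements close to the identity, so it can be computed in a finite Heisenberg group. The answer is
\[
T^-T^+=q^{2\rho_f(Z)-2\rho_0(Z)}E ,
\]
where $E$ is a projection given by averaging over a lattice in the centralizer of $f$ in $\fu$. The scalar is the rate at which $Z(\varpi)$ contracts the stable directions of the orbit of $f$. If $\pi$ is unitary, then $T^-$ is the adjoint of $T^+$, and the formula bounds the norm of $T^+$. If the orbit of $f$ is maximal, then $E=1$, and the formula inverts $T^+$.

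The dimension count for $V_n$, and the triviality of the action of the centralizer at a maximal orbit, are ideas of \cite{MW87}. Products of idempotents of this kind are also computed there, to compare $V_n$ with degenerate Whittaker models. What we add is to keep $n$ fixed, to use the exact value of the scalar, and to combine it with Jacquet's lemma and unitarity. We give full proofs, in a form that includes $p=2$.

For Theorem~\ref{main5}, we use a one-dimensional module of a Hecke algebra with unequal parameters. It is of trivial type at one vertex and of Steinberg type at the other. A large cuspidal factor at the first vertex then makes the contributions of the two vertices incomparable.

\subsection{Remarks on the hypotheses}

The assumption on $p$ in Theorem~\ref{main5} is needed for the results quoted in Section~\ref{sec5}, and to have enough characters of the finite tori. The other theorems need no such assumption, and they do not use the local Langlands correspondence.

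We leave two converse statements open. We do not prove that every $F$-distinguished orbit is maximal for some tempered representation. Nor do we classify the cases of equality in Theorem~\ref{main3}(i).

\subsection{Organization of this paper}

Section~\ref{sec2} detects wavefront sets by characters of small compact subgroups. Section~\ref{sec3} relates these characters to Jacquet modules and proves the formula for $T^-T^+$. Theorems~\ref{main1}--\ref{main4} and Corollary~\ref{generic} are proved in Section~\ref{sec4}. Section~\ref{sec5}, which is independent of Sections~\ref{sec2}--\ref{sec4}, proves Theorem~\ref{main5}.

\section{Wavefront sets and small compact subgroups}\label{sec2}

Fix a representation $\pi$ of $G$ and a nilpotent element $f\in\fg$. The alternating form
\[
B(X,Y):=\apair{f,[X,Y]}
\]
has radical $\fg^f$. A \emph{lattice} is a compact open $\fo$-submodule. A lattice $M\subset\fg$ is called \emph{small} if $B(M,M)\subset2\fo$. In a statement that holds for large $n$, the bound on $n$ may depend on $\pi$, on $f$ and on the finitely many lattices involved.

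\subsection{Weyl operators}

For $X$ in a given lattice and $n$ large, put
\[
W_n(X):=\psi(-\varpi^{-n}\apair{f,X})\,\pi(\exp\varpi^nX).
\]
For a small lattice $M$, put
\[
\pi_n(M):=\{v\in\pi\ :\ W_n(X)v=v\text{ for all }X\in M\}.
\]

\begin{lem}\label{weyl}
Let $M\subset M'$ be lattices in $\fg$ with $B(M,M')\subset2\fo$, and let $n$ be large.
\begin{enumerate}
\item[(i)] The set $\exp(\varpi^nM)$ is a compact open subgroup, and the map $\exp(\varpi^nX)\mapsto\psi(\varpi^{-n}\apair{f,X})$ is a character of it. Hence $\pi_n(M)$ is finite-dimensional and is exact in $\pi$.
\item[(ii)] The operators $W_n(X)$ with $X\in M'$ preserve $\pi_n(M)$. On this space,
\begin{equation}\label{ccr}
\begin{aligned}
W_n(X)W_n(Y)&=\psi(\tfrac12B(X,Y))\,W_n(X+Y)\\
&=\psi(B(X,Y))\,W_n(Y)W_n(X).
\end{aligned}
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
By the Campbell--Hausdorff formula, there is a constant $c$ such that, for large $n$ and $X,Y\in M'$,
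\begin{equation}\label{ch}
\begin{aligned}
\exp(\varpi^nX)\exp(\varpi^nY)&=\exp\bigl(\varpi^n(X+Y+R)\bigr)\\
&=\exp\bigl(\varpi^n(X+Y)\bigr)\exp(\varpi^nR'),
\end{aligned}
\end{equation}
where $R,R'\in\frac12\varpi^n[X,Y]+\varpi^{2n-c}M'$. For large $n$, both $R$ and $R'$ lie in $M$, and
\[
\psi(\varpi^{-n}\apair{f,R})=\psi(\varpi^{-n}\apair{f,R'})=\psi(\tfrac12B(X,Y)).
\]
The first line of \eqref{ch} now gives (i). The second line shows that \eqref{ccr} holds when applied to any $v\in\pi_n(M)$. Taking $X\in M$ in \eqref{ccr}, we find that $W_n(Y)v\in\pi_n(M)$.
\end{proof}

Any lattice $M'$ contains arbitrarily small lattices $M$ as in the lemma, and $\pi_n(M)$ grows when $M$ shrinks. So, for a given small lattice $M_0$ and large $n$, we may use \eqref{ccr} on $\pi_n(M_0)$ and its translates, for $X$ and $Y$ in any lattice fixed in advance. We shall do this without further comment.

\subsection{Dimensions}

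The next lemma is a variant of the computation in \cite[I.11--I.13]{MW87}.

\begin{lem}\label{dim}
Let $M$ be a small lattice, let $M^0$ be a lattice in $\fg^f$, and let $n$ be large.
\begin{enumerate}
\item[(i)] If $f\notin\ScO(\pi)$, then $\pi_n(M)=0$.
\item[(ii)] If the orbit $\CO$ of $f$ belongs to $\ScO(\pi)^{\max}$, then $\pi_n(M)\ne0$, and $W_n(X)$ is the identity on $\pi_n(M)$ for all $X\in M^0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M^*=\{Y\in\fg:\apair{Y,M}\subset\fo\}$. The idempotent that projects onto $\pi_n(M)$ has the form $\phi\circ\log$, where $\widehat\phi$ is the characteristic function of $\varpi^{-2n}f+\varpi^{-n}M^*$. By \eqref{lce} and the homogeneity of nilpotent orbital integrals,
\begin{equation}\label{dimformula}
\dim\pi_n(M)=\sum_{\CO'}c_{\CO'}(\pi)\,q^{n\dim\CO'}\mu_{\CO'}(f+\varpi^nM^*).
\end{equation}
For large $n$, only the orbits $\CO'$ with $f\in\overline{\CO'}$ contribute. This proves (i).

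In case (ii), the only term left is that of $\CO$, and $c_\CO(\pi)\ne0$. The orbit $\CO$ is a locally closed analytic submanifold with tangent space $\mathcal T=[\fg,f]=(\fg^f)^\perp$ at $f$. Near $f$, it is the image of a map $y\mapsto f+y+O(|y|^2)$ defined near $0\in\mathcal T$, and $\mu_\CO$ corresponds to a Haar measure on $\mathcal T$. Hence, for large $n$,
\[
\dim\pi_n(M)=c_\CO(\pi)\operatorname{vol}(M^*\cap\mathcal T)\ne0 .
\]
The lattice $M+M^0$ is small, and $(M+M^0)^*\cap\mathcal T=M^*\cap\mathcal T$. So the inclusion $\pi_n(M+M^0)\subset\pi_n(M)$ is an equality.
\end{proof}

\begin{cor}\label{ind}
If $\pi$ embeds in $i_P\sigma$, then every $\CO\in\ScO(\pi)^{\max}$ meets $\ScO(\sigma)+\fu$.
\end{cor}

\begin{proof}
Take $f\in\CO$. By Lemma~\ref{dim}(ii), the space $(i_P\sigma)_n(M)$ is nonzero for large $n$. By Lemma~\ref{dim}(i), we get $f\in\ScO(i_P\sigma)$. The formula for induced characters gives $\ScO(i_P\sigma)\subset\Ad(G)(\ScO(\sigma)+\fu)$; see \cite[II.1.3]{MW87}.
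\end{proof}

\section{Composition law}\label{sec3}

Fix a cocharacter $Z$ and a nilpotent element $f\in\fl$. Write
\[
a=Z(\varpi),\qquad \rho_0=\rho_0(Z),\qquad\rho_f=\rho_f(Z).
\]
Since $f$ has degree zero, $B(\fg_i,\fg_j)=0$ unless $i+j=0$. Moreover, $B$ induces a perfect pairing between $\fg_j/\fg_j^f$ and $\fg_{-j}/\fg_{-j}^f$. In particular $\rho_f(-Z)=\rho_f(Z)$.

\subsection{The spaces $V_n$}

Choose lattices $\Lambda_j\subset\fg_j$ with the following properties.
\begin{itemize}
\item We have $B(\Lambda_0,\Lambda_0)\subset2\fo$.
\item For $j\ne0$, the images of $\Lambda_j$ and $\Lambda_{-j}$ modulo $\fg^f$ are dual lattices for $B$.
\end{itemize}
Put $\Lambda^\pm=\bigoplus_{\pm j>0}\Lambda_j$ and $\Lambda=\Lambda^-\oplus\Lambda_0\oplus\Lambda^+$. We write $X=X^-+X_0+X^+$ for $X\in\Lambda$. For large $n$, the group $K_n=\exp(\varpi^n\Lambda)$ has an Iwahori decomposition
\[
K_n=K_n^+K_n^0K_n^-=K_n^-K_n^0K_n^+,
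\]
where $K_n^\pm=\exp(\varpi^n\Lambda^\pm)$ and $K_n^0=\exp(\varpi^n\Lambda_0)$.

\begin{lem}\label{char}
For large $n$, the formula
\[
\chi_n(\exp\varpi^nX)=\psi\bigl(\varpi^{-n}\apair{f,X}+\tfrac12B(X^+,X^-)\bigr)
\]
defines a character of $K_n$. It is trivial on $K_n^+$ and $K_n^-$.
\end{lem}

\begin{proof}
By \eqref{ch}, the failure of multiplicativity at $(X,Y)$ is $\psi$ applied to
\[
\tfrac12\bigl(B(X,Y)+B(X^+,Y^-)+B(Y^+,X^-)\bigr)=B(X^+,Y^-)+\tfrac12B(X_0,Y_0).
\]
This lies in $\fo$. The last assertion holds because $\apair{f,\fg_j}=0$ for $j\ne0$.
\end{proof}

The quadratic term matters only when $p=2$. The pair $(K_n,\chi_n)$ does not change when $Z$ is replaced by $-Z$.

Let $V_n\subset\pi$ be the $\chi_n$-eigenspace of $K_n$, and let $e_n:\pi\to V_n$ be the $K_n$-equivariant projection. The lattice
\[
M_\Lambda:=2\Lambda^-\oplus\Lambda_0\oplus\Lambda^+
\]
is small, and $V_n\subset\pi_n(M_\Lambda)$. Define endomorphisms of $V_n$ by
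\[
T^+v=e_n\pi(a)v,\qquad T^-v=e_n\pi(a^{-1})v .
\]
All integrals over compact groups below are taken with total mass one.

\subsection{Jacquet modules}

We apply the notation of Section~\ref{sec2} to $L$ as well, with the small lattice $\Lambda_0\subset\fl$. The following is Jacquet's lemma with a character; compare \cite[\S\S3.3, 4.1]{Ca74}.

\begin{lem}\label{jac}
The natural map $V_n\to(r_P\pi)_n(\Lambda_0)$ is surjective. It carries $q^{\rho_0}T^+$ to the action of $a$, and $T^+$ is nilpotent on its kernel. The same holds for $\overline P$, $T^-$ and $a^{-1}$.
\end{lem}

\begin{proof}
Suppose that $w\in\pi$ is fixed by $K_n^-$ and transforms by $\chi_n$ under $K_n^0$. Then $e_nw$ is the average of $w$ over $K_n^+$, so $e_nw$ and $w$ have the same image in $r_P\pi$. This applies to $w=\pi(a)v$ with $v\in V_n$, because $a^{-1}K_n^-a\subset K_n^-$. The modulus character of $P$ has value $q^{-2\rho_0}$ at $a$, which gives the assertion about $q^{\rho_0}T^+$. Since $aK_n^+a^{-1}\subset K_n^+$, we also obtain
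\begin{equation}\label{Tk}
(T^+)^hv=\pi(a^h)\int_{a^{-h}K_n^+a^h}\pi(u)v\,du\qquad(h\geqslant1).
\end{equation}
The groups $a^{-h}K_n^+a^h$ exhaust $U$. So \eqref{Tk} vanishes for large $h$ if $v$ maps to zero.

Let $\overline w\in(r_P\pi)_n(\Lambda_0)$. Lift it to a vector $w$ that transfor$\,$ms by $\chi_n$ under $K_n^0$. For large $h$, the vector $\pi(a^h)w$ is fixed by $K_n^-$, so $a^h\overline w$ lies in the image of $V_n$. This image is finite-dimensional and stable under $a$, hence under $a^{-1}$. Therefore it contains $\overline w$.
\end{proof}

\subsection{Composing the two operators}

Put $\Lambda'=\Ad(a^{-1})\Lambda^+$. It is a lattice in $\fu$ containing $\Lambda^+$.

\begin{thm}\label{comp}
For large $n$, the operator
\[
E:=\int_{\Lambda'\cap\fg^f}W_n(X)\,dX
\]
preserves $V_n$ and is idempotent on it, and
\[
T^-T^+=q^{2\rho_f-2\rho_0}E .
\]
\end{thm}

\begin{proof}
Let $v\in V_n$. The exponential map preserves Haar measure on $\fu$, and $\apair{f,\fu}=0$. So \eqref{Tk} with $h=1$ gives
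\begin{equation}\label{TT}
T^-T^+v=\int_{\Lambda'}e_nW_n(X)v\,dX .
\end{equation}
By \eqref{ccr}, the vector $W_n(X)v$ is an eigenvector of $K_n$, with character
\[
\exp(\varpi^nY)\longmapsto\chi_n(\exp\varpi^nY)\,\psi(B(Y^-,X)).
\]
Thus $e_n$ fixes $W_n(X)v$ if $B(\Lambda^-,X)\subset\fo$, and annihilates it otherwise. By the duality of $\Lambda^+$ and $\Lambda^-$, the first case occurs exactly when $X$ belongs to
\[
\Lambda^\sharp:=\Lambda^++(\Lambda'\cap\fg^f).
\]
The index $[\Lambda':\Lambda^\sharp]$ equals the index of the image of $\Lambda^+$ in the image of $\Lambda'$ in $\fu/(\fu\cap\fg^f)$. Hence
\[
[\Lambda':\Lambda^\sharp]=\prod_{j>0}q^{\,j\dim(\fg_j/\fg_j^f)}=q^{2\rho_0-2\rho_f}.
\]
Since $B$ vanishes on $\fu$, the map $X\mapsto W_n(X)$ is an action of the additive group $\Lambda^\sharp$ on $V_n$. It is trivial on $\Lambda^+$. Its average is therefore the idempotent $E$, and \eqref{TT} gives the formula.
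\end{proof}

\begin{prop}\label{max}
Suppose that the orbit of $f$ belongs to $\ScO(\pi)^{\max}$. Then $V_n\ne0$ and $E=1$ for large $n$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{dim}(ii) to $M_\Lambda$ and $M^0=(\Lambda+\Lambda')\cap\fg^f$. It shows that $\pi_n(M_\Lambda)\ne0$, and that $W_n(X)$ acts trivially on this space for $X\in M^0$. In particular $E=1$.

By \eqref{ccr}, the operators $W_n(Y)$ with $Y\in\Lambda^-$ define an action of $\Lambda^-$ on $\pi_n(M_\Lambda)$. Let $v\ne0$ be an eigenvector. Its character is trivial on $2\Lambda^-$ and on $\Lambda^-\cap\fg^f$. So it has the form $Y\mapsto\psi(B(X,Y))$ with $X\in\frac12\Lambda^+$. By \eqref{ccr} again, $W_n(X)v$ is fixed by $W_n(Y)$ for $Y$ in each of $\Lambda^-$, $\Lambda_0$ and $\Lambda^+$. It is thus a nonzero vector of $V_n$.
\end{proof}

\section{Rational wavefront sets of tempered and unitary representations}\label{sec4}

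\subsection{Proof of Theorems~\ref{main2} and~\ref{main1}}

Let $\CO\in\ScO(\pi)^{\max}$ and $f\in\CO\cap\fl$, and take $n$ large. By Theorem~\ref{comp} and Proposition~\ref{max},
\[
(q^{\rho_0}T^-)(q^{\rho_0}T^+)=q^{2\rho_f}
\]
on the nonzero finite-dimensional space $V_n$. Let $\omega$ be an eigenvalue of $q^{\rho_0}T^+$. Then $\omega\ne0$, and $\omega'=q^{2\rho_f}/\omega$ is an eigenvalue of $q^{\rho_0}T^-$. By Lemma~\ref{jac}, these are eigenvalues of $a$ on $r_P\pi$ and of $a^{-1}$ on $r_{\overline P}\pi$. This proves Theorem~\ref{main2}.

Now let $\pi$ be tempered, and suppose that $\CO$ is not $F$-distinguished. Then we can choose $Z$ with $\fu\ne0$ and an element $f\in\CO\cap\fl$. The operator $\operatorname{ad}f$ is nilpotent on each $\fg_j$, so $\rho_f(Z)>0$. Theorem~\ref{main2} then contradicts \eqref{cas}.

Finally, a standard module has the form $i_Q(\tau\otimes\chi)$, with $\tau$ tempered and $\chi$ unramified. Near the identity, its character agrees with that of the tempered representation $i_Q\tau$. This completes the proof of Theorem~\ref{main1}. \qed

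\subsection{Proof of Theorem~\ref{main3}}

Let $\pi$ be unitary, and let $f\in\fl$ be nilpotent. Then $e_n$ and $E$ are orthogonal projections, and $T^-$ is the adjoint of $T^+$. By Theorem~\ref{comp},
\begin{equation}\label{norm}
\|q^{\rho_0}T^+\|\leqslant q^{\rho_f}.
\end{equation}

(i) Suppose first that the $L$-orbit of $f$ belongs to $\ScO(\sigma)^{\max}$. By Lemma~\ref{dim}(ii) for $L$, we have $\sigma_n(\Lambda_0)\ne0$ for large $n$. By exactness, $\omega_\sigma(a)$ is an eigenvalue of $a$ on $(r_P\pi)_n(\Lambda_0)$. Lemma~\ref{jac} shows that
\begin{equation}\label{eig}
\omega_\sigma(a)\text{ is an eigenvalue of }q^{\rho_0}T^+\text{ on }V_n .
\end{equation}
So \eqref{norm} gives $\nu_\sigma(Z)\leqslant\rho_f(Z)$.

A general $f\in\ScO(\sigma)$ lies in the closure of a maximal orbit $\Ad(L)f'$. The dimension of a kernel is upper semicontinuous, so $\rho_{f'}(Z)\leqslant\rho_f(Z)$. This proves (i).

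(ii) By Proposition~\ref{max}, the operator $q^{\rho_0-\rho_f}T^+$ is unitary on $V_n\ne0$. Lemma~\ref{jac} gives $(r_P\pi)_n(\Lambda_0)\ne0$ for all large $n$. Since $r_P\pi$ has finite length, Lemma~\ref{dim}(i) shows that $f\in\ScO(\sigma)$ for some irreducible subquotient $\sigma$.

Let $\sigma$ be any such subquotient. We claim that $\Ad(L)f\in\ScO(\sigma)^{\max}$. Choose $f'$ as in the proof of (i). By \eqref{eig}, the spaces $V_n$ attached to $f'$ are nonzero, so $f'\in\ScO(\pi)$ by Lemma~\ref{dim}(i). The maximality of $\CO$ forces $f'\in\CO$. Now $\CO\cap\fl$ is the fixed locus of $Z$ in $\CO$. It is a manifold whose tangent space at $x$ is $[\fg,x]\cap\fl=[\fl,x]$. Hence each $L$-orbit is open in it, and so also closed. It follows that $f\in\Ad(L)f'$, as claimed.

Thus \eqref{eig} applies to $f$, and $|\omega_\sigma(a)|=q^{\rho_f}$. \qed

\subsection{Proof of Theorem~\ref{main4} and Corollary~\ref{generic}}

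The first inequality in Theorem~\ref{main4} follows from Theorem~\ref{main3}(ii). For the second, we may assume that $r_P\pi\ne0$. This representation is the direct sum of the generalized eigenspaces of $a$. So it has an irreducible quotient $\sigma$ with $\nu_\sigma(Z)=\nu_\pi(Z)$. By Frobenius reciprocity, $\pi$ embeds in $i_P\sigma$. Corollary~\ref{ind} gives an element $f\in\pr(\CO\cap\fp)$ lying in $\ScO(\sigma)$, and Theorem~\ref{main3}(i) gives $\nu_\pi(Z)\leqslant\rho_f(Z)$. This proves Theorem~\ref{main4}.

Now let $\pi$ be generic. Then $\ScO(\pi)^{\max}$ contains a regular orbit $\CO$, by \cite{Ro75,MW87,Va14}. A regular nilpotent element lies in only one Borel subalgebra, so $\pr(\CO\cap\fp)$ consists of regular nilpotent elements of $\fl$. These all have the same $\rho_f(Z)$. Hence
\begin{equation}\label{weak}
\nu_\pi(Z)\leqslant\rho_f(Z)
\end{equation}
for every irreducible generic unitary $\pi$.

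To exclude equality, we deform $\pi$. By the standard module theorem \cite{HM07,HO13}, we have $\pi=i_Q(\tau\otimes\chi)$, where $\tau$ is tempered and generic, and $\chi$ is a positive unramified character in the Langlands chamber. Put $\pi_t=i_Q(\tau\otimes\chi^t)$.

Since $\pi$ is Hermitian, some Weyl element sends $(Q,\tau,\chi)$ to $(\overline Q,\tau,\chi^{-1})$. The long intertwining operator then gives invariant Hermitian forms on the $\pi_t$ with $t>0$, depending continuously on $t$. For $t$ near $1$, the representation $\pi_t$ is irreducible. So these forms are nondegenerate there, and they remain definite. Thus \eqref{weak} holds for $\pi_t$ when $t$ is near $1$.

By the geometric lemma, $\nu_{\pi_t}(Z)$ is the maximum of finitely many affine functions of $t$. Their values at $t=0$ are at most $0$, by \eqref{cas}. If one of them were equal to $\rho_f(Z)>0$ at $t=1$, it would exceed $\rho_f(Z)$ for $t>1$. This contradicts \eqref{weak}. \qed

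\section{Rational wavefront sets in depth zero}\label{sec5}

We treat the two cases of Theorem~\ref{main5} together, with the following notation. Let $F'/F$ be the unramified quadratic extension.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
 &G&\sG_n&H&\sH\\ \hline
d=1&\text{unitary for }F'/F&\RU_n(q)&F'^\times&\GL_1(q^2)\\
d=2&\text{symplectic}&\Sp_{2n}(q)&\GL_2(F)&\GL_2(q)
\end{array}
\]
A vertex $x$ of the building of $G$ is given by a lattice $\mathcal L$ in the standard module with $\varpi\mathcal L^\vee\subset\mathcal L\subset\mathcal L^\vee$. It has \emph{type} $(r,s)$ if $\mathcal L/\varpi\mathcal L^\vee$ and $\mathcal L^\vee/\mathcal L$ have dimensions $dr$ and $ds$. The group $G$ preserves types. The stabilizer $G_x$ is a parahoric subgroup with reductive quotient
\[
G_x/G_{x,+}=\sG_r\times\sG_s .
\]
Throughout this section, $p$ is large as in Theorem~\ref{main5}.

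\subsection{Characters of the reductive quotients}

For $d=1$, let $\Xi$ be the set of $(q+1)$-st roots of unity in $\overline{\mathbb F}_q$. For $d=2$, let $\Xi$ be the set of such roots $\zeta\ne\pm1$, taken up to inversion.

A family of partitions $\bl=(\lambda_\zeta)_{\zeta\in\Xi}$ of total size $n$ determines a semisimple class in the dual group of $\sG_n$, with centralizer $\prod_\zeta\RU_{|\lambda_\zeta|}(q)$. It also determines a unipotent character of this centralizer. We label these so that a partition with one row gives the Steinberg character. Let $\chi_{\bl}$ be the irreducible character of $\sG_n$ given by the Jordan decomposition. Let $\xi_\zeta$ be the cuspidal character of $\sH$ attached to $\zeta$.

We use three standard facts. For (a), see \cite{Lu92}, or \cite[Theorem~7.7]{Wang26} in the symplectic case. For (b) and (c), see \cite[Chapter~4]{GM20}.
\begin{enumerate}
\item[(a)] The Kawanaka wavefront orbit of $\chi_{\bl}$ has partition $d\cdot\sum_\zeta\lambda_\zeta$, where partitions are added row by row.
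\item[(b)] If each $\lambda_\zeta$ is one of $\varnothing$, $[1]$, $[2,1]$, then $\chi_{\bl}$ is cuspidal.
\item[(c)] The Harish-Chandra induction of $\xi_\zeta\otimes\chi_{\bl}$ from $\sH\times\sG_n$ to $\sG_{n+2}$ is the sum of the characters obtained by adding a domino to $\lambda_\zeta$. For $\lambda_\zeta=\varnothing$ this gives $[2]$ and $[1,1]$, with degrees in the ratio $q:1$. For $\lambda_\zeta=[1]$ it gives $[3]$ and $[1,1,1]$, with degrees in the ratio $q^3:1$.
\end{enumerate}

\subsection{Parahoric restriction}

If $P=LU$ and $x$ lies in the building of $L$, then \cite[Proposition~6.7]{MP96} gives an isomorphism
\begin{equation}\label{MP}
(\pi^{G_{x,+}})^{U\cap G_x}\simeq(r_P\pi)^{L_{x,+}} .
\end{equation}
The left side is a Harish-Chandra restriction of $\pi^{G_{x,+}}$. We also use the following result.

\begin{prop}[Barbasch--Moy, DeBacker, Okada]\label{BM}
Let $\pi$ be irreducible of depth zero. Let $x$ run over the vertices, and let $(\lambda,\mu)$ run over the Kawanaka wavefront orbits of the irreducible constituents of $\pi^{G_{x,+}}$. Then $\ScO(\pi)^{\max,\rm st}$ is the set of maximal elements, for the dominance order, among the partitions $\lambda\cup\mu$.
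\end{prop}

This is proved for general groups in \cite{BM97,DeB02,Ok21}; a short account is in \cite{AGS22}. For our groups, the lift to $\fg$ of a nilpotent orbit with partitions $(\lambda,\mu)$ has partition $\lambda\cup\mu$.

\subsection{Construction of the representation}

Fix $k$ and $m$ as in Theorem~\ref{main5}, and distinct elements $\zeta_1,\dots,\zeta_k\in\Xi$. Choose families $\ba$ and $\bb$ with disjoint supports as follows.
\begin{itemize}
\item The family $\ba$ takes the value $[1]$ at $3k+2m$ elements.
\item The family $\bb$ takes the value $[1]$ at $\zeta_1,\dots,\zeta_k$, and $[2,1]$ at $m$ further elements.
\end{itemize}
All other values are empty. The sizes are $r=3k+2m$ and $s=k+3m$.

Let $G_0$ be the group of our family having a vertex of type $(r,s)$. Let $\sigma$ be its representation compactly induced from $\chi_{\ba}\otimes\chi_{\bb}$. By (b), it is irreducible and supercuspidal. For $h\geqslant1$, let $G_h$ be the group of the same Witt tower with Levi subgroup $H^h\times G_0$. We take $G=G_k$; note that $r+s+2k=N$.

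For $I\subset\{1,\dots,k\}$, let $\ba^I$ be obtained from $\ba$ by placing $[1,1]$ at $\zeta_i$ for $i\in I$. Let $\bb^I$ be obtained from $\bb$ by replacing $[1]$ with $[3]$ at $\zeta_i$ for $i\in I$. We write $\times$ and $\rtimes$ for normalized parabolic induction, as usual.

\begin{lem}\label{rank1}
For each $i$, there is an irreducible square-integrable representation $\pi_i$ of $G_1$ with the following properties.
\begin{enumerate}
\item[(i)] Its parahoric restriction is $\chi_{\ba^{\{i\}}}\otimes\chi_{\bb}$ at a vertex of type $(r+2,s)$, and $\chi_{\ba}\otimes\chi_{\bb^{\{i\}}}$ at a vertex of type $(r,s+2)$.
\item[(ii)] Its Jacquet module for $H\times G_0$ is $\tau_i\otimes\sigma$. Here $\tau_i$ is a depth-zero supercuspidal representation of $H$ containing $\xi_{\zeta_i}$, and it is the twist of a unitary one by a positive power of $|\det|$.
\end{enumerate}
\end{lem}

\begin{proof}
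Take an edge joining vertices of these two types. Its parahoric subgroup has reductive quotient $\sG_r\times\sH\times\sG_s$. The cuspidal representation $\chi_{\ba}\otimes\xi_{\zeta_i}\otimes\chi_{\bb}$ of this quotient is a type \cite{Mo99,MP96}. By \cite{Mo93} and (c), its Hecke algebra is that of the infinite dihedral group, with generators satisfying
\[
(S_0-q)(S_0+1)=0,\qquad(S_1-q^3)(S_1+1)=0 .
\]
The elements $S_0$ and $S_1$ generate the endomorphism algebras of the Harish-Chandra inductions at the two vertices. In each case, the eigenvalue $-1$ belongs to the constituent of larger degree.

Let $\pi_i$ correspond to the character $\eta$ given by $\eta(S_0)=q$ and $\eta(S_1)=-1$. Its parahoric restrictions at the two vertices lie in the Harish-Chandra series of the type \cite[Theorem~6.11]{MP96}. So (i) follows from (c).

The correspondence preserves square-integrability \cite{BHK11}, and $\eta$ is square-integrable if $\sum_w|\eta(S_w)|^2q_w^{-1}$ converges. Here $q_w$ is the product of the parameters along a reduced word for $w$. In this sum, each letter $s_0$ contributes a factor $q$, and each letter $s_1$ a factor $q^{-3}$. The letters alternate, so the sum converges.

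The type occurs once in $\pi_i$. By \eqref{MP}, the Jacquet module is therefore irreducible. Its exponent is positive by Casselman's criterion.
\end{proof}

\begin{lem}\label{ds}
The representation $\Pi=\tau_1\times\dots\times\tau_k\rtimes\sigma$ has a unique irreducible subrepresentation $\pi$. It is square-integrable and of depth zero. Every irreducible subquotient of its Jacquet module for $H^{k-1}\times G_1$ has the form $\bigl(\bigotimes_{i'\ne i}\tau_{i'}\bigr)\otimes\pi_i$, for some $i$ and some order of the factors.
\end{lem}

\begin{proof}
By the geometric lemma, the Jacquet module of $\Pi$ for $H^k\times G_0$ has $2^kk!$ composition factors. They arise by permuting the $\tau_i$ and replacing some of them by their (conjugate) duals. These factors are distinct, because the $\zeta_i$ are distinct and the exponents are nonzero. The Jacquet module of any irreducible subrepresentation contains $\tau_1\otimes\dots\otimes\tau_k\otimes\sigma$. So $\pi$ is unique. Its supercuspidal support has depth zero, hence so does $\pi$.

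The $\tau_i$ lie in distinct inertial classes, so $\tau_1\times\dots\times\tau_k$ does not depend on the order of the factors. Since $\pi_i\subset\tau_i\rtimes\sigma$, uniqueness gives
\[
\pi\subset\Bigl(\prod_{i'\ne i}\tau_{i'}\Bigr)\rtimes\pi_i\qquad\text{for each }i .
\]
The dual of $\tau_i$ does not occur in the Jacquet module of the right side. So only permutations of $\tau_1,\dots,\tau_k$ occur in the Jacquet module of $\pi$. Casselman's criterion shows that $\pi$ is square-integrable. The last assertion follows by transitivity of Jacquet functors, since $\pi_i$ is the only subquotient of $\tau_i\rtimes\sigma$ whose Jacquet module contains $\tau_i\otimes\sigma$.
\end{proof}

\begin{lem}\label{res}
As $x$ runs over the vertices, the irreducible constituents of $\pi^{G_{x,+}}$ are exactly the characters $\chi_{\ba^I}\otimes\chi_{\bb^{I'}}$, where $\{1,\dots,k\}=I\sqcup I'$.
\end{lem}

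\begin{proof}
The cuspidal supports of all these constituents are associate \cite[Theorem~6.11]{MP96}. So each of them arises from $\chi_{\ba}\otimes\chi_{\bb}$ by attaching the $\xi_{\zeta_i}$ with $i\in I$ to the first factor and those with $i\in I'$ to the second, for some decomposition $I\sqcup I'$.

Every decomposition occurs. Indeed, choose $x$ in the building of $H^k\times G_0$, above the given vertex for $G_0$, so that the $i$-th copy of $\sH$ lies in the first factor of $G_x/G_{x,+}$ exactly when $i\in I$. Then apply \eqref{MP}.

By (c), a constituent belonging to $I\sqcup I'$ has the form $\chi_{\bl}\otimes\chi_{\bmu}$, where one domino has been added at each $\zeta_i$. It is added to $\ba$ if $i\in I$, and to $\bb$ if $i\in I'$. Fix $i$, and remove the other $k-1$ dominoes by Harish-Chandra restriction. By \eqref{MP} and Lemma~\ref{ds}, the resulting character occurs in a parahoric restriction of $\pi_i$. Lemma~\ref{rank1}(i) now determines the domino at $\zeta_i$, as asserted.
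\end{proof}

\subsection{Proof of Theorem~\ref{main5}}

Let $|I|=j$. By (a), the Kawanaka wavefront orbit of $\chi_{\ba^I}\otimes\chi_{\bb^{I'}}$ is given by the pair
\[
d\cdot[3k+2m+j,\ j],\qquad d\cdot[3k+2m-2j,\ m].
\]
Its union is the partition $\lambda^{(j)}$ displayed in Theorem~\ref{main5}. The largest part of $\lambda^{(j)}$ increases strictly with $j$. The sum of its two largest parts is $d(6k+4m-j)$, which decreases strictly. So the partitions $\lambda^{(0)},\dots,\lambda^{(k)}$ are pairwise incomparable. By Proposition~\ref{BM} and Lemma~\ref{res}, they form $\ScO(\pi)^{\max,\rm st}$.

Finally, write $\lambda^{(j)}=d\cdot[\kappa_1,\kappa_2,\dots]$ in decreasing order. For both values of $d$, the centralizer of an element of this orbit has dimension $\sum_i(2i-1)\kappa_i$. If $m=k$, this equals
\[
(5k+j)+3(5k-2j)+5k+7j=25k+2j .
\]
Hence the $k+1$ orbits have different dimensions. \qed

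\begin{thebibliography}{CMBO}

\bibitem[AGS22]{AGS22} A. Aizenbud, D. Gourevitch and E. Sayag, \emph{Irreducibility of wave-front sets for depth zero cuspidal representations}, arXiv:2205.14695.

\bibitem[AC26]{AC26} H. Atobe and D. Ciubotaru, \emph{Endoscopic transfer and the wavefront upper bound conjecture}, arXiv:2602.22504.

\bibitem[BC09]{BC09} D. Barbasch and D. Ciubotaru, \emph{Whittaker unitary dual of affine graded Hecke algebras of type $E$}, Compos. Math. \textbf{145} (2009).

\bibitem[BM97]{BM97} D. Barbasch and A. Moy, \emph{Local character expansions}, Ann. Sci. \'Ecole Norm. Sup. \textbf{30} (1997).

\bibitem[Be84]{Be84} J. Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$ (non-Archimedean case)}, Lecture Notes in Math. \textbf{1041}, Springer, 1984.

\bibitem[BHK11]{BHK11} C. Bushnell, G. Henniart and P. Kutzko, \emph{Types and explicit Plancherel formul\ae\ for reductive $p$-adic groups}, Clay Math. Proc. \textbf{13}, 2011.

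\bibitem[Ca74]{Ca74} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1974.

\bibitem[CMBO]{CMBO} D. Ciubotaru, L. Mason-Brown and E. Okada, \emph{Wavefront sets of unipotent representations of reductive $p$-adic groups I}, arXiv:2112.14354.

\bibitem[DeB02]{DeB02} S. DeBacker, \emph{Homogeneity results for invariant distributions of a reductive $p$-adic group}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002); \emph{Parametrizing nilpotent orbits via Bruhat--Tits theory}, Ann. of Math. \textbf{156} (2002).

\bibitem[De26]{De26} T. Deng, \emph{Generalized Whittaker models and rational orbit closures for reductive groups}, arXiv:2611.37361.

\bibitem[GM20]{GM20} M. Geck and G. Malle, \emph{The character theory of finite groups of Lie type: a guided tour}, Cambridge Univ. Press, 2020.

\bibitem[GGS21]{GGS21} R. Gomez, D. Gourevitch and S. Sahi, \emph{Whittaker supports for representations of reductive groups}, Ann. Inst. Fourier \textbf{71} (2021).

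\bibitem[GS19]{GS19} D. Gourevitch and S. Sahi, \emph{Generalized and degenerate Whittaker quotients and Fourier coefficients}, arXiv:1808.00890.

\bibitem[HC99]{HC99} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, Univ. Lecture Ser. \textbf{16}, Amer. Math. Soc., 1999.

\bibitem[Ha12]{Ha12} B. Harris, \emph{Tempered representations and nilpotent orbits}, Represent. Theory \textbf{16} (2012).

\bibitem[HM07]{HM07} V. Heiermann and G. Mui\'c, \emph{On the standard modules conjecture}, Math. Z. \textbf{255} (2007).

\bibitem[HO13]{HO13} V. Heiermann and E. Opdam, \emph{On the tempered $L$-functions conjecture}, Amer. J. Math. \textbf{135} (2013).

\bibitem[Ho82]{Ho82} R. Howe, \emph{On a notion of rank for unitary representations of the classical groups}, in: Harmonic analysis and group representations, Liguori, 1982.

\bibitem[JS81]{JS81} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. \textbf{103} (1981).

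\bibitem[LMT04]{LMT04} E. Lapid, G. Mui\'c and M. Tadi\'c, \emph{On the generic unitary dual of quasisplit classical groups}, Int. Math. Res. Not. (2004), no.~26.

\bibitem[Li89]{Li89} J.-S. Li, \emph{On the classification of irreducible low rank unitary representations of classical groups}, Compos. Math. \textbf{71} (1989).

\bibitem[LS06]{LS06} H. Y. Loke and G. Savin, \emph{Rank and matrix coefficients for simply laced groups}, J. Reine Angew. Math. \textbf{599} (2006).

\bibitem[Lu92]{Lu92} G. Lusztig, \emph{A unipotent support for irreducible representations}, Adv. Math. \textbf{94} (1992).

\bibitem[M\oe96]{Moe96} C. M\oe glin, \emph{Front d'onde des repr\'esentations des groupes classiques $p$-adiques}, Amer. J. Math. \textbf{118} (1996).

\bibitem[MW87]{MW87} C. M\oe glin and J.-L. Waldspurger, \emph{Mod\`eles de Whittaker d\'eg\'en\'er\'es pour des groupes $p$-adiques}, Math. Z. \textbf{196} (1987).

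\bibitem[Mo93]{Mo93} L. Morris, \emph{Tamely ramified intertwining algebras}, Invent. Math. \textbf{114} (1993).

\bibitem[Mo99]{Mo99} L. Morris, \emph{Level zero $G$-types}, Compos. Math. \textbf{118} (1999).

\bibitem[MP96]{MP96} A. Moy and G. Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. \textbf{71} (1996).

\bibitem[Ok21]{Ok21} E. Okada, \emph{The wavefront set over a maximal unramified field extension}, preprint, 2021.

\bibitem[Ro75]{Ro75} F. Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Lecture Notes in Math. \textbf{466}, Springer, 1975.

\bibitem[Sa07]{Sa07} H. Salmasian, \emph{A notion of rank for unitary representations of reductive groups based on Kirillov's orbit method}, Duke Math. J. \textbf{136} (2007).

\bibitem[Ts24]{Ts24} C.-C. Tsai, \emph{Geometric wave-front set may not be a singleton}, J. Amer. Math. Soc. \textbf{37} (2024).

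\bibitem[Va14]{Va14} S. Varma, \emph{On a result of M\oe glin and Waldspurger in residual characteristic $2$}, Math. Z. \textbf{277} (2014).

\bibitem[Wal03]{Wal03} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003).

\bibitem[Wan26]{Wang26} Z. Wang, \emph{Rational wavefront sets and the descent method for finite classical groups}, arXiv:2606.09230.

\end{thebibliography}

\end{document}
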